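# Universality of ODE blow-up for the focusing wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_{tt}-\Delta u=|u|^{p-1}u$ in dimension $N\ge2$, for arbitrary finite-energy data and without symmetry. For all $p$ up to, and slightly beyond, the conformal exponent, we prove that at every first blow-up point the solution converges in similarity variables to the ODE blow-up solution. The same holds, up to a Lorentz boost, at almost every non-characteristic point. For the cubic equation in three dimensions this proves the conjecture of Bizoń, Chmaj and Tabor, for all blow-up data and not only generic radial data. The main tool is a new monotonicity formula whose weight extends outside the light cone. In the whole energy-subcritical range we also prove that first blow-up occurs at the ODE rate, and that every entire self-similar profile is constant.

## 1. Introduction

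Consider real solutions of
$$u_{tt}-\Delta u=|u|^{p-1}u,\qquad (u,u_t)|_{t=0}\in H^1\times L^2(\mathbb R^N),\qquad N\ge2, \tag{1.1}$$
with $1<p<p_S$. Here $p_S=\frac{N+2}{N-2}$, and $p_S=\infty$ if $N=2$. Put
$$p_c=\frac{N+3}{N-1},\qquad a=\frac2{p-1},\qquad \kappa=(a(a+1))^{a/2}.$$
The equation has the ODE blow-up solution $\kappa(T-t)^{-a}$. On the basis of radial simulations in three dimensions, Bizoń, Chmaj and Tabor [BCT] conjectured that it describes the blow-up of generic large data. This conjecture motivated Donninger's proof of linear stability [D].

A solution that is not global has a maximal domain $\{0\le t<T(x)\}$, where $T$ is 1-Lipschitz. A point $x_0$ is *non-characteristic* if, for some $\delta\in(0,1)$,
$$T(x)\ge T(x_0)-\delta|x-x_0|\quad\text{near }x_0. \tag{1.2}$$
The similarity variables at $x_0$ are
$$w(s,y)=e^{-as}u\big(T(x_0)-e^{-s},\,x_0+e^{-s}y\big).$$
In these variables the Lorentz boosts of the ODE solution are
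$$\kappa_b(y)=\kappa(1-|b|^2)^{a/2}(1+b\cdot y)^{-a},\qquad |b|<1.$$
We write $\|\cdot\|_A$ for the norm of $H^1\times L^2(\{|y|<A\})$.

### Previous results

A recent survey is [Z].

*The profile.* Merle and Zaag proved that $w\to\pm\kappa_b$ at non-characteristic points when $N=1$ [MZ2], and for radial solutions away from the origin [MZ3]. Caffarelli and Friedman [CF] treated $N\le3$ under positivity and monotonicity conditions on the data. Apart from these cases, convergence in higher dimensions was known for perturbations of ODE blow-up, by the stability results of Donninger and Schörkhuber [DS], Merle and Zaag [MZ4], Ostermann [O], and Kadar and Li [KL].

The obstacle for large data, identified in [MZ4], is that self-similar solutions in the light cone are not classified. For $N=p=3$ there are infinitely many radial ones [BBMW]. Radial profiles have been studied by ODE methods in [KW, BCT, BBMW].

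*The rate.* For $p\le p_c$, Merle and Zaag [MZ1] proved that $\|(w,w_s)\|_1$ is bounded at non-characteristic points, building on [AM]. For $p_c<p<p_S$ the rate was open, even at first blow-up points. Let $I(\tau)$ be the integral of $|\nabla_{t,x}u|^2$ over the part of the backward light cone where $T(x_0)-t\sim\tau$. The best unconditional bound, due to Hamza and Zaag [HZ] and improving [KSV], is $I(\tau)=O(|\log\tau|^{-\ell})$ for every $\ell$. The ODE rate is the power $\tau^{N-1-2a}$. Kaabi [K] obtained that rate assuming approximation by explicit profiles.

### New results

Call $x_0$ *supported, with slope $b$*, if $|b|<1$ and
$$T(x)\ge T(x_0)+b\cdot(x-x_0)-o(|x-x_0|)\quad\text{as }x\to x_0.$$
Every local minimum of $T$ is supported with slope $0$.

**Theorem 1 (universality).** For each $N\ge2$ there is $p_*\in(p_c,p_S)$ such that the following holds for $1<p<p_*$. Let $u$ be any blow-up solution of (1.1), and let $x_0$ be supported with slope $b$. Then, for one choice of sign,
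$$\big\|(w,w_s)(s)\mp(\kappa_b,0)\big\|_A\to0\quad\text{as }s\to\infty,\qquad\text{for every }A<1/|b|.$$

**Corollary 2.** Let $1<p<p_*$ and let $u$ be any blow-up solution of (1.1).

1. $T$ attains its minimum. At every local minimum, $w\to\pm\kappa$.
2. The points at which $w$ converges to some $\pm\kappa_b$ are dense and of full Lebesgue measure in the non-characteristic set.
3. If $p<p_c$, the supported points form an open set on which $T$ is $C^1$.
4. If $N=p=3$ and the data are smooth, then at every local minimum $x_0$, with $T_0=T(x_0)$,
$$(T_0-t)\,u\big(t,x_0+(T_0-t)y\big)\to\pm\sqrt2\quad\text{in }C^\infty_{\rm loc}(\mathbb R^3)\text{ as }t\to T_0.$$

The next two theorems hold in the whole subcritical range. Put $\delta_p=\sqrt{1-4/(p+1)^2}$.

**Theorem 3 (rate).** Let $1<p<p_S$. Suppose that either

- (1.2) holds with $\delta<\delta_p$, and $1<A<1/\delta$; or
- $x_0$ is supported with slope $b$, and $1<A<1/|b|$.

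Then $c\le\|(w,w_s)(s)\|_A\le C$ for all large $s$. The constants $c,C>0$ depend only on $N,p,A$ and on $\delta$ or $b$.

**Theorem 4 (self-similar solutions).** Let $1<p<p_S$. If $(-t)^{-a}w(x/(-t))$ is a locally finite-energy solution on $\{t<0\}$, in the sense of Section 2, then $w\equiv0$ or $w\equiv\pm\kappa$. No symmetry, sign or growth condition is assumed.

In Theorem 1, "supported" cannot be weakened to "non-characteristic", because of the solutions in [BBMW]. Theorem 3 fails at $N=3$, $p=p_S$ [KST]. Theorem 4 fails in the supercritical case $p=3$, $N\ge5$ [GS].

Two questions remain open. We do not determine the profile for $p_*\le p<p_S$, and our $p_*$ is not explicit. For $p>p_c$, we obtain the rate at almost every non-characteristic point, but not at all of them.

### Method

The strategy follows Giga and Kohn's treatment of the heat equation [GK]. Since the light cone contains many self-similar solutions, the proof must use the region outside it. This was suggested by the observation in [BBMW] that the non-constant radial cubic profiles are all singular there.

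At a supported point, limits of rescaled solutions live on a half-space. We construct a scale-invariant Lyapunov functional on the half-space whose dissipation controls $\nabla w$ as well as $w_s$. The dissipation of the functional in [AM, MZ1] controls only $w_s$.

## 2. Preliminaries

Set $n=2a+2$. Then
$$\frac1{p+1}=\frac12-\frac1n=\frac an,\qquad p<p_S\iff n>N,\qquad p\le p_c\iff n\ge N+1.$$
We write $\partial=(\partial_t,\nabla)$, $\Box=\partial_t^2-\Delta$, and $\langle\xi,\eta\rangle=\xi_0\eta_0-\xi'\cdot\eta'$. Also,
$$e(u)=|\partial u|^2+|u|^{p+1},\qquad u[t]=(u,u_t)(t),\qquad u_\lambda(t,x)=\lambda^au(\lambda t,\lambda x).$$
Thus $\iint_{\lambda K}e(u)=\lambda^{N+1-n}\iint_Ke(u_\lambda)$.

A *solution* on an open set $\Omega\subset\mathbb R^{1+N}$ is a distributional solution such that, on every cylinder $I\times O\Subset\Omega$,
$$u[\cdot]\in C(I;H^1\times L^2(O)),\qquad |u|^{p-1}\in L^{(N+1)/2}(I\times O). \tag{2.1}$$
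We use the standard subcritical local theory; see [GV] and [KSV].

**(L1)** The Cauchy problem is locally solvable in $H^1\times L^2(\mathbb R^N)$. For sufficiently small data the solution exists for $|t|<2$, with uniform bounds for the norms in (2.1).

**(L2)** Uniqueness holds in domains of dependence, even if $C$ is replaced by $L^\infty$ in (2.1). In particular, that replacement does not enlarge the class of solutions.

**(L3)** Solutions satisfy the identities obtained by multiplying the equation by $\phi u$ and by $Yu$, where $\phi$ is a test function and $Y=\sum_{i=0}^N Y^i\partial_i$ is a test vector field:
$$\iint \phi\big(\langle\partial u,\partial u\rangle+|u|^{p+1}\big)=\frac12\iint u^2\,\Box\phi, \tag{2.2}$$
$$\iint \sum_i\langle\partial Y^i,\partial u\rangle\,\partial_iu-(\operatorname{div}Y)\Big(\frac12\langle\partial u,\partial u\rangle+\frac{|u|^{p+1}}{p+1}\Big)=0. \tag{2.3}$$
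Here $\operatorname{div}$ is the space-time divergence.

We call $u\in H^1_{\rm loc}\cap L^{p+1}_{\rm loc}(\Omega)$ *conservative* if it satisfies (2.2) and (2.3). This notion is Lorentz invariant. Whenever we change Lorentz frame, we use only these two identities.

From now on we translate the blow-up point to the origin and **reverse time**. Then $w(s,\cdot)=u_\lambda(1,\cdot)$ with $\lambda=e^{-s}$, and
$$w_s=-(a+\partial_t+x\cdot\nabla)u_\lambda\big|_{t=1}.$$
So it suffices to study $u_\lambda[1]$ as $\lambda\to0$.

At a supported point, put $H=\{t+b\cdot x>0\}$. Near the origin, the domain of $u$ contains every closed cone in $H\cup\{0\}$, apart from its vertex.

## 3. The blow-up rate and compactness

Let $\mathcal C_\delta=\{\delta|x|<t\}$. The first lemma localizes the combination of (2.2) with the energy identity that underlies Levine's blow-up argument [L].

**Lemma 5.** Let $0<\delta<\delta_p$, let $u$ be conservative in $\mathcal C_\delta\cap\{t<L\}$, and put
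$$\mathcal A=\frac1L\iint_{\mathcal C_\delta\cap\{L/2<t<L\}}e(u).$$
For every space-time ball $B$ of radius $r$ with $2B\subset\mathcal C_\delta\cap\{t<L/4\}$,
$$\iint_Be(u)\le C(N,p,\delta)\,r\,(r^{N-n}+\mathcal A).$$

*Proof.* Choose $h>1$ and $\theta\in(\frac1{p+1},\frac12)$ with $h\delta<\sqrt{1-4\theta^2}$. Fix an integer $M\ge n+2$. Let $\Phi$ vanish on $(-\infty,1]$, with
$$\Phi'(\sigma)=\big((\sigma-1)(h-\sigma)\big)_+^M.$$
For $(t_1,x_1)\in\mathcal C_\delta$ with $t_1<L/4$, and $0<\lambda\le L$, set
$$\omega(x)=\big(\lambda^2+\delta^2|x-x_1|^2\big)^{1/2},\qquad \psi=\Phi\big((t-t_1)/\omega\big). \tag{3.1}$$
Then $\psi$ is supported in $\mathcal C_\delta$, and its derivatives are supported in the layer $\{\omega\le t-t_1\le h\omega\}$. They satisfy
$$\psi_t=\omega^{-1}\Phi',\qquad|\nabla\psi|\le h\delta\,\psi_t,\qquad |\Box\psi_t|\le C\omega^{-3}(\Phi')^{1-2/n}.$$

Let $\zeta(t)$ be a cutoff at scale $L$, equal to $1$ for $t\le L/2$ and to $0$ for $t\ge3L/4$. Add (2.3) with $Y=\zeta\psi\partial_t$ to (2.2) with $\phi=\theta\zeta\psi_t$. The terms in which $\zeta$ is not differentiated are $\zeta$ times
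$$\psi_t\Big[(\tfrac12+\theta)u_t^2+(\tfrac12-\theta)|\nabla u|^2+(\theta-\tfrac1{p+1})|u|^{p+1}\Big]-u_t\nabla\psi\cdot\nabla u-\tfrac\theta2u^2\,\Box\psi_t.$$
By the choice of $h$ and $\theta$, the sum of all terms but the last is at least $2c\,\psi_te(u)$, for some $c>0$. Since $(p+1)(1-2/n)=2$, Young's inequality bounds the last term in absolute value by
$$c\,\psi_t|u|^{p+1}+C\omega^{-1-n}.$$
Because $n>N$, the integral of $\omega^{-1-n}$ over the layer is $C\lambda^{N-n}$.

On the part of the layer where $t\ge L/2$ we have $\omega\ge L/(4h)$. Hence the terms with derivatives of $\zeta$ are bounded by
$$C\big(L^{-1}e(u)+L^{-3}u^2\big)\le C\big(L^{-1}e(u)+L^{-1-n}\big).$$
Altogether,
$$\iint\zeta\psi_t\,e(u)\le C(\lambda^{N-n}+\mathcal A).$$

We have $\psi_t\ge c/\lambda$ on a ball of radius $c\lambda$ centred at $(t_1+\frac{1+h}2\lambda,x_1)$. With $\lambda=r/h$, every point of $B$ is such a centre for some $(t_1,x_1)\in2B$. A bounded number of these balls cover $B$. ∎

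To pass from time averages to fixed times, we use the flux through null hyperplanes, which has a sign.

**Lemma 6.** Let $u$ be a solution on $\Omega$ with $\iint_\Omega e(u)\le M$. On each cylinder $I\times O\Subset\Omega$, the norms in (2.1) are bounded in terms of $M,N,p,\Omega$ and the cylinder.

*Proof.* Let $\varphi\ge0$ be a cutoff in $\Omega$, equal to $1$ near the cylinder. For $c\in\mathbb R$, apply (2.3) to
$$Y=\varphi\arctan\Big(\frac{t\mp x_j-c}r\Big)(\partial_t\pm\partial_j).$$
The terms where the derivative falls on the arctangent add up to
$$\frac{\varphi\,r\,(u_t\pm\partial_ju)^2}{r^2+(t\mp x_j-c)^2}.$$
The other terms are bounded by $Ce(u)$. Summing over $j$ and the signs, we get
$$\iint_{B_r}|\partial u|^2\le Cr$$
for all small balls $B_r$ centred in the cylinder.

By Poincaré's inequality, the means of $u$ over $B_r$ and $B_{2r}$ differ by at most $Cr^{1-N/2}$. Summing over dyadic scales gives
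$$\iint_{B_r}\big(|\partial u|^2+r^{-2}u^2\big)\le Cr\log^2r.$$
If we rescale $B_r$ to the unit ball, the rescaled solution therefore has squared $H^1(B_1)$ norm at most $Cr^{n-N}\log^2r$.

Fix $r$ so that this is small. On some slice $t=t_0$ with $|t_0|<1/10$, the rescaled data are then small in $H^1\times L^2(|x|<9/10)$. Cut them off and apply (L1) and (L2). This bounds the norms (2.1) on $B_{1/3}$. A covering argument finishes the proof. ∎

**Proof of Theorem 3.** In the first case, choose $\delta<\delta'<\min(\delta_p,1/A)$. Apply Lemma 5 in $\mathcal C_{\delta'}$ with a small fixed $L$, for which $\mathcal A<\infty$. For every compact $K\subset\mathcal C_{\delta'}$ and small $\lambda$, it gives
$$\iint_Ke(u_\lambda)\le C_K(1+\lambda^{n-N}\mathcal A).$$
Hence
$$\limsup_{\lambda\to0}\iint_Ke(u_\lambda)\le C_K. \tag{3.2}$$
In the second case, pass to the Lorentz frame in which $H=\{t>0\}$. There Lemma 5 applies with every small $\delta$, so (3.2) holds for every compact $K\subset H$. In both cases Lemma 6, applied in the original frame, gives the upper bound.

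Now let $A>1$. If $\|u_\lambda[1]\|_A$ were smaller than a suitable constant $c_A>0$, we could cut off these data outside a ball of radius greater than $1$. By (L1) and (L2), $u$ would then extend past the origin, contradicting maximality. So
$$\|u_\lambda[1]\|_A\ge c_A\quad\text{for all small }\lambda. \tag{3.3}$$
∎

**Lemma 7 (compactness).** Let $u$ be a solution and let $\lambda_k\to\lambda_\infty\in\{0,\infty\}$. Suppose that for each compact $K\subset H$, the function $u_\lambda$ is defined near $K$ for $\lambda$ near $\lambda_\infty$, and
$$M_K:=\limsup_{\lambda\to\lambda_\infty}\iint_Ke(u_\lambda)<\infty.$$
Then a subsequence of $u_{\lambda_k}$ converges to a solution $U$ on $H$. The convergence is strong in $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}(H)$, and in $H^1_{\rm loc}\times L^2_{\rm loc}$ on every time slice. Moreover,
$$\sup_{\Lambda>0}\iint_Ke(U_\Lambda)<\infty\quad\text{for every compact }K\subset H. \tag{3.4}$$

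*Proof.* Write $u^k=u_{\lambda_k}$. By Lemma 6, $u^k[t]$ is locally bounded in $H^1\times L^2$, so $u^k_{tt}$ is locally bounded in $H^{-1}$. By the Rellich and Arzelà–Ascoli theorems, a subsequence converges locally in $C_tL^{p+1}_x$, and weakly in $H^1_{\rm loc}\times L^2_{\rm loc}$ on every slice. The limit $U$ is a solution by Lemma 6 and (L2). It satisfies (3.4) by lower semicontinuity.

To prove strong space-time convergence, use the frame in which $H=\{t>0\}$. Along a subsequence, $\partial_i(u^k-U)\,\partial_j(u^k-U)$ converges weakly to a positive semidefinite matrix of measures $m_{ij}$.

Subtracting (2.2) for $u^k$ and for $U$ gives $m_{00}=\sum_{j\ge1}m_{jj}$. Consequently $|(m_{0j})_{j\ge1}|\le m_{00}$. Now subtract (2.3) for $u^k$ and for $U$, with $Y=\zeta\psi\partial_t$ as in Lemma 5. This gives
$$(1-h\delta)\iint\zeta\psi_t\,dm_{00}\le\frac CL\,m_{00}\big(\mathcal C_\delta\cap\{L/2\le t\le L\}\big)\le CL^{N-n}.$$
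The last inequality follows from the hypothesis by scaling. Letting $L\to\infty$ and varying the parameters in (3.1), we get $m_{00}=0$. Hence $m=0$.

Return to the original frame. For a test function $\varphi\ge0$ and a time $t_0$, (2.3) yields
$$\int_{t=t_0}\varphi\Big(\frac{|\partial u^k|^2}2-\frac{|u^k|^{p+1}}{p+1}\Big)=\iint_{t<t_0}\varphi_t\Big(\frac{|\partial u^k|^2}2-\frac{|u^k|^{p+1}}{p+1}\Big)-u^k_t\,\nabla\varphi\cdot\nabla u^k.$$
The same identity holds for $U$, and the right sides converge. Therefore $\int\varphi|\partial u^k(t_0)|^2\to\int\varphi|\partial U(t_0)|^2$, and the convergence on the slice is strong. ∎

**Lemma 8.** Let $U$ be conservative on $H=\{t>0\}$ and satisfy (3.4). For every compact interval $I\subset(0,\infty)$,
$$\sup_{\Lambda>0}\ \sup_{x_1\in\mathbb R^N}\ \int_I\int_{|x-x_1|<1}\big(e(U_\Lambda)+U_\Lambda^2\big)\le C(N,p,I). \tag{3.5}$$

*Proof.* Apply Lemma 5 to $U_\Lambda$ in the translated cone $(0,x_1)+\mathcal C_{\delta_p/2}$. By (3.4), $\mathcal A=O(L^{N-n})$, which tends to $0$ as $L\to\infty$. So the integral of $e(U_\Lambda)$ over the ball with centre $(t,x_1)$ and radius $t/4$ is at most $C(N,p)\,t^{N+1-n}$, for all $t>0$ and $x_1$. Finally, $U_\Lambda^2\le1+|U_\Lambda|^{p+1}$. ∎

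## 4. The multiplier

In Sections 4 and 5 we work on $\{t>0\}$ and write $v=t^au$. The ODE solutions are then the constants $v=\pm\kappa$. For a vector field $Y$, define
$$Q_Y(\xi)=\sum_i\langle\partial Y^i,\xi\rangle\xi_i-\frac{\operatorname{div}Y}n\langle\xi,\xi\rangle,\qquad \beta_Y=\frac{\operatorname{div}Y}n-\frac{Y^0}t.$$
Let
$$\mathcal L=\Box-\frac{2a}t\partial_t-\frac n{t^2}.$$
This is the linearization at $\kappa$ of the equation for $v$. A direct computation gives
$$\mathcal L(\phi/t)=t^{-1}\big(\Box\phi-\tfrac nt\phi_t\big). \tag{4.1}$$

**Lemma 9.** If $u$ is conservative and $Y$ is a test vector field, then
$$\iint t^{-2a}Q_Y(\partial v)=\frac a2\iint u^2\,\mathcal L\beta_Y. \tag{4.2}$$

*Proof.* Let $D=\operatorname{div}Y$. Adding (2.3) to (2.2) with $\phi=D/(p+1)$ cancels the nonlinear term:
$$\iint Q_Y(\partial u)=\frac a{2n}\iint u^2\,\Box D.$$
The symmetric matrix $Q^{ij}$ of $Q_Y$ satisfies
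$$Q^{00}=Y^0_t-\frac Dn,\qquad \sum_i\partial_iQ^{0i}=\frac12\Box Y^0+\frac anD_t.$$
Since $t^{-a}\partial v=\partial u+(au/t,0)$,
$$t^{-2a}Q_Y(\partial v)=Q_Y(\partial u)+\frac at\sum_iQ^{0i}\partial_i(u^2)+\frac{a^2}{t^2}Q^{00}u^2.$$
Integrate by parts and use $a+1=n/2$. The left side of (4.2) becomes
$$\frac a2\iint u^2\Big[\frac1n\mathcal LD-\frac1t\Big(\Box Y^0-\frac ntY^0_t\Big)\Big].$$
By (4.1), the bracket equals $\mathcal L\beta_Y$. ∎

We now construct a field for which the left side of (4.2) is positive, the right side vanishes, and the identity is scale invariant.

**Proposition 10.** There is $p_*\in(p_c,p_S)$ such that for $1<p<p_*$ there exists a vector field $X$ on $\{t>0\}$, homogeneous of degree $n-N$, with the following properties.

- **(a)** $X\in W^{1,1}_{\rm loc}\cap L^\infty_{\rm loc}$ and $\beta_X\in L^n_{\rm loc}$. For large $|x|$, $X(1,x)$ is smooth and $\nabla^jX(1,x)=O(|x|^{-N-1-j})$ for all $j\ge0$.
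- **(b)** $\mathcal L\beta_X=0$ in the sense of distributions.
- **(c)** $Q_X$ is positive definite almost everywhere.

*Proof.* We take
$$X=\chi\,\partial_t+\Gamma\,(t\partial_t+x\cdot\nabla),$$
where $\chi$ and $\Gamma$ depend on $t$ and $R=|x|$, and are homogeneous of degrees $n-N$ and $n-N-1$. The second summand has divergence $n\Gamma$. Therefore
$$Q_X(\xi)=\frac{\chi_t}n\big((n-1)\xi_0^2+|\xi'|^2\big)-\xi_0\nabla\chi\cdot\xi'+(\Gamma_t\xi_0-\nabla\Gamma\cdot\xi')(t\xi_0+x\cdot\xi'), \tag{4.3}$$
$$\beta_X=\frac{\chi_t}n-\frac\chi t=-\frac1{nt}\nabla\cdot(x\chi).$$
By (4.1),
$$\mathcal L\beta_X=-\frac1{nt}\nabla\cdot(x\,\mathcal M_N\chi),\qquad\text{where}\quad \mathcal M_d=\partial_t^2-\frac nt\partial_t-\partial_R^2-\frac{d+1}R\partial_R. \tag{4.4}$$

In Steps 1 and 2 we fix a real number $d\ge2$, which plays the role of the dimension, and suppose that $n=d+\varepsilon$ with $0<\varepsilon\le1$.

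**Step 1: the weight $\chi$.** Define
$$\chi(t,R)=\int_0^1(t^2-\sigma^2R^2)_+^{\varepsilon/2}\,\frac{\sigma^d\,d\sigma}{\sqrt{1-\sigma^2}}=:t^\varepsilon f(R/t). \tag{4.5}$$
Let $G(q)=q_+^{\varepsilon/2}$ and $q=t^2-\sigma^2R^2$. Using $qG''=(\frac\varepsilon2-1)G'$, we find
$$\mathcal M_d[G(q)]=4\sigma^2R^2(1-\sigma^2)G''(q)+2\big((d+2)\sigma^2-d-1\big)G'(q).$$
Equivalently,
$$\frac{\sigma^d}{\sqrt{1-\sigma^2}}\,\mathcal M_d[G(q)]=-2\,\partial_\sigma\Big[\sigma^{d+1}\sqrt{1-\sigma^2}\,G'(q)\Big].$$
Since $q_t\ne0$, the expressions $G^{(j)}(q)$ are distributions in $t>0$ that depend smoothly on $(\sigma,R^2)$. So the computation is valid across $q=0$. Integrating in $\sigma$ gives
$$\mathcal M_d\chi=0. \tag{4.6}$$

The function $f$ is positive, nonincreasing and locally absolutely continuous. Put $F(r)=\chi_t(1,r)=\varepsilon f-rf'$. Then
$$F(r)=\varepsilon\int_0^{\min(1,1/r)}(1-\sigma^2r^2)^{\varepsilon/2-1}\frac{\sigma^d\,d\sigma}{\sqrt{1-\sigma^2}}.$$
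For $r>1$, a change of variable gives
$$f=r^{-d}\int_0^1\frac{(1-\sigma^2)^{\varepsilon/2}\sigma^d}{\sqrt{r^2-\sigma^2}}\,d\sigma,\qquad F=\varepsilon r^{-d}\int_0^1\frac{(1-\sigma^2)^{\varepsilon/2-1}\sigma^d}{\sqrt{r^2-\sigma^2}}\,d\sigma.$$
Hence $f$ is smooth for $r\ne1$, and $f^{(j)}=O(r^{-d-1-j})$ at infinity. Since $1-r^2\le1-\sigma^2r^2$, we also have
$$0\le-rf'<F,\qquad(1-r^2)F\le\varepsilon f. \tag{4.7}$$

Both $1-\sigma^2r^2$ (for $r<1$) and $r^2-\sigma^2$ (for $r>1$) are at least $\max(|1-r^2|,1-\sigma^2)$. So the integrands for $F$ are at most $|1-r^2|^{-\theta}(1-\sigma^2)^{\theta+(\varepsilon-3)/2}$ for $0\le\theta\le\frac12$. It follows that
$$F+|f'|\le C|1-r|^{-\theta}\quad\text{on }[\tfrac12,2],\qquad\text{whenever }\tfrac{1-\varepsilon}2<\theta\le\tfrac12. \tag{4.8}$$
For $\theta=\frac18$ the constant is uniform in $\varepsilon\in[\frac78,1]$.

**Step 2: the correction $\Gamma$.** We show that, for $\varepsilon$ equal or close to $1$, there is $\Gamma=t^{\varepsilon-1}g(R/t)$ for which the right side of (4.3) is positive definite at almost every radius. That expression makes sense for $x$ in a Euclidean space of any dimension.

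By homogeneity take $t=1$ and $|x|=r$. Let $\rho$ be the radial component of $\xi'$ and $\xi^\perp$ the remainder. Put $\alpha=\xi_0+r\rho$ and $m=1-1/n$. Then (4.3) equals
$$P_0\alpha^2+P_1\alpha\rho+P_2\rho^2+\frac Fn|\xi^\perp|^2, \tag{4.9}$$
where
$$\begin{aligned}
P_0&=mF+(\varepsilon-1)g-rg',\\
P_1&=-2mrF-f'-(\varepsilon-1)rg+(r^2-1)g',\\
P_2&=\varepsilon f+m(r^2-1)F.
\end{aligned}$$
By (4.7),
$$P_2\ge\varepsilon f/n>0. \tag{4.10}$$
It remains to arrange that $4P_0P_2>P_1^2$.

Let $f_1$ denote $f$ for $\varepsilon=1$. For small $\eta>0$, let $g$ be the absolutely continuous function that vanishes for $r\ge d+1$ and satisfies
$$g'=-|1-r|^{-1/2}\ \text{ for }|r-1|<\eta,\qquad g'=\Big(\frac{f_1}{r^2-1}\Big)'\ \text{ elsewhere on }[0,d+1].$$
It is bounded and does not depend on $\varepsilon$. There are three regions.

*(i) $|r-1|<\eta$.* Suppose $\varepsilon\ge\frac78$ and $(1-\varepsilon)\sup|g|\le1$. By (4.8) and (4.10),
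$$P_0\ge\tfrac12|1-r|^{-1/2}-1,\qquad|P_1|\le C|1-r|^{-1/8},\qquad P_2\ge1/C,$$
where $C$ depends only on $d$. Fix $\eta$ so small that these bounds imply $4P_0P_2>P_1^2$.

*(ii) The rest of $[0,d+1]$.* For $\varepsilon=1$, substituting $g'$ gives
$$P_1=-\frac{2rP_2}{r^2-1},\qquad P_0-\frac{P_1^2}{4P_2}=\frac{f+(r^2-1)F/n}{(r^2-1)^2}.$$
The last expression is positive by (4.7). The region is compact and avoids $r=1$. By continuity, the strict inequality persists for $\varepsilon$ close to $1$.

*(iii) $r>d+1$.* Here $g=0$, and $|f'|\le F/r\le F/n$. So (4.3) is at least
$$\frac Fn\big(\xi_0^2+|\xi'|^2-|\xi_0||\xi'|\big),$$
which is positive definite.

Thus positivity holds for $\varepsilon_*(d)<\varepsilon\le1$, with some $\varepsilon_*(d)\in(0,1)$. We increase $\varepsilon_*(d)$ if necessary, so that (4.8) holds with some $\theta<1/n$. Then $F\in L^n_{\rm loc}$.

**Step 3: $p\ge p_c$.** Define $p_*$ as the exponent for which $n=N+\varepsilon_*(N)$. For $p_c\le p<p_*$, Steps 1 and 2 with $d=N$ give (a), (b) and (c).

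**Step 4: $p<p_c$.** We descend from the real dimension $d=n-1>N$, in which $p$ is conformal. Let $\chi,\Gamma$ be the functions constructed for this $d$ and $\varepsilon=1$. Define $X$ using
$$(\bar\chi,\bar\Gamma)(t,x)=\int_0^\infty(\chi,\Gamma)\big(t,\sqrt{|x|^2+z^2}\big)\,z^{d-N-1}\,dz.$$
These functions have the required degrees $n-N$ and $n-N-1$.

On functions of $R=\sqrt{|x|^2+z^2}$, the measure $z^{d-N-1}dz\,dx$ reduces to a multiple of $R^{d-1}dR$. So the local integrability in (a) follows from Steps 1 and 2 and Hölder's inequality. The decay in (a) follows from the decay of $f$ and the compact support of $g$.

On the same functions,
$$\mathcal M_d=\mathcal M_N-z^{N+1-d}\,\partial_z\,z^{d-N-1}\partial_z,$$
where $\mathcal M_N$ acts in $(t,|x|)$. After testing in $t$, $\chi$ is a smooth function of $R^2$. The last term therefore integrates to zero against $z^{d-N-1}dz$, since the boundary term at $z=0$ is $O(z^{d-N})$. Hence $\mathcal M_N\bar\chi=0$, and (4.4) gives (b).

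Finally, $Q_X(\xi)$ is the integral against $z^{d-N-1}dz$ of the form (4.3) at the point $(x,z)$ and the covector $(\xi_0,\xi',0)$. So (c) follows from Step 2. ∎

## 5. The monotonicity formula

For a vector field $X$, put
$$J=t^{-2a}\Big[v_t\,Xv-\frac{X^0}2\langle\partial v,\partial v\rangle\Big]+X^0\Big[\frac{a(a+1)}{2t^2}u^2-\frac{|u|^{p+1}}{p+1}\Big]+a\beta_X\Big[2uu_t+\frac atu^2\Big].$$
Fix a smooth nondecreasing function $\zeta_1(t)$, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Define
$$E[u]=\iint\Big(\zeta_1'J+\frac a2\zeta_1''\beta_Xu^2\Big).$$
Clearly $E[-u]=E[u]$.

Let $X$ be the field of Proposition 10. On functions satisfying (3.5), $E$ is bounded, and it is continuous for convergence in $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}$. Indeed, the region $|x|>R$ contributes $O(1/R)$ by (a). The term $\beta_Xuu_t$ is controlled by Hölder's inequality, because $\frac1n+\frac1{p+1}+\frac12=1$.

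**Proposition 11.** Let $1<p<p_*$, and let $u$ be conservative on $\{t>0\}$ and satisfy (3.4). For $0<2\lambda<\Lambda$,
$$\int_{2\lambda}^\Lambda\int_{\mathbb R^N}t^{-2a}Q_X(\partial v)\,dx\,dt\le E[u_\Lambda]-E[u_\lambda]. \tag{5.1}$$

*Proof.* First let $X$ be any smooth field which, with all its derivatives, is $O(|x|^{-N-1})$ locally uniformly in $t$. Let $\zeta\in C_c^\infty(0,\infty)$. By Lemma 8 we may remove a spatial cutoff and apply (4.2) to $Y=\zeta X$. We have
$$Q_Y(\partial v)=\zeta Q_X(\partial v)+\zeta'\Big[v_tXv-\frac{X^0}n\langle\partial v,\partial v\rangle\Big],\qquad\beta_Y=\zeta\beta_X+\frac{\zeta'X^0}n.$$
An integration by parts in $t$ gives
$$\iint u^2\mathcal L(\zeta\beta_X)=\iint\zeta u^2\mathcal L\beta_X-\zeta''\beta_Xu^2-2\zeta'\beta_X\Big[2uu_t+\frac atu^2\Big].$$
For $\phi=\zeta'X^0$, identity (2.2) gives
$$\iint u^2\mathcal L\phi=2\iint\phi\Big[t^{-2a}\langle\partial v,\partial v\rangle-\frac{(a+1)^2}{t^2}u^2+|u|^{p+1}\Big].$$
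Substituting these into (4.2), we obtain
$$\iint\zeta\,t^{-2a}Q_X(\partial v)=\frac a2\iint\zeta u^2\mathcal L\beta_X-\iint\Big(\zeta'J+\frac a2\zeta''\beta_Xu^2\Big). \tag{5.2}$$

Now let $X$ be the field of Proposition 10, and let $\zeta=\zeta_1(t/\lambda)-\zeta_1(t/\Lambda)$. Convolve $X$ in $x$ with a nonnegative mollifier. By homogeneity the result is smooth in $(t,x)$. The operations $X\mapsto Q_X$ and $X\mapsto\mathcal L\beta_X$ are linear and commute with translations in $x$. So the mollified field still has $Q\ge0$ and $\mathcal L\beta=0$.

Apply (5.2) to the mollified field and remove the mollification. On the left use Fatou's lemma. On the right use (a) and (3.5). By scaling, the limit of the right side is $E[u_\Lambda]-E[u_\lambda]$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** We may assume $1<A<1/|b|$. Let $\lambda_k\to0$. By (3.2) and Lemma 7, a subsequence of $u_{\lambda_k}$ converges to a solution $U$ on $H$ satisfying (3.4). By (3.3) and the strong convergence on slices,
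$$\|U_\Lambda[1]\|_A\ge c_A\quad\text{for every }\Lambda>0.$$

Apply Lemma 7 to $U$. It gives sequences $\Lambda_j^-\to0$ and $\Lambda_j^+\to\infty$ along which $U_{\Lambda_j^\pm}$ converges to a solution $W^\pm$. The lower bound passes to these limits, so $W^\pm\not\equiv0$.

Now use the Lorentz frame in which $H=\{t>0\}$; the change of frame commutes with scaling. Since $E[U_\Lambda]$ is bounded, (5.1) shows that
$$\mathcal D=\iint_{t>0}t^{-2a}Q_X\big(\partial(t^aU)\big)<\infty.$$
For a compact interval $I\subset(0,\infty)$, the corresponding integral for $U_\Lambda$ over $t\in I$ equals the integral for $U$ over $t\in\Lambda I$. It therefore tends to zero as $\Lambda\to0$ or $\Lambda\to\infty$.

By Fatou's lemma and Proposition 10(c), $t^aW^\pm$ is constant. By (2.2), a nonzero constant value must be $\kappa$ or $-\kappa$. Since $E$ is even, $E[W^+]=E[W^-]$. Applying (5.1) with $\lambda=\Lambda_j^-$ and $\Lambda=\Lambda_j^+$ gives
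$$\mathcal D\le E[W^+]-E[W^-]=0.$$
So $t^aU$ is itself constant, equal to $\pm\kappa$. In the original frame,
$$U=\pm\kappa(1-|b|^2)^{a/2}(t+b\cdot x)^{-a}.$$

Thus, as $\lambda\to0$, the curve $u_\lambda[1]$ approaches a two-point set in the norm $\|\cdot\|_A$. The curve is continuous, so it converges to one of the two points. In similarity variables these points are $\pm(\kappa_b,0)$. ∎

**Proof of Corollary 2.**

(1) The data are small near spatial infinity. So $T(x)\to\infty$ as $|x|\to\infty$, by (L1), (L2) and scaling. Hence $T$ attains its minimum. Theorem 1 applies at each local minimum with $b=0$.

(2) By Rademacher's theorem, $T$ is differentiable almost everywhere. At a non-characteristic point of differentiability we have $|\nabla T|\le\delta<1$, so that point is supported.

For density, let $x_0$ satisfy (1.2) and take $\delta<\delta'<1$. Minimize
$$T(x)+\delta'\sqrt{|x-x_0|^2+\lambda^2}$$
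over a small closed ball about $x_0$. A minimizer $x_\lambda$ satisfies $(\delta'-\delta)|x_\lambda-x_0|\le\delta'\lambda$. So $x_\lambda\to x_0$ as $\lambda\to0$. For small $\lambda$ it is an interior minimizer, and is therefore supported.

(3) Let $\mathcal R_0$ be the set of non-characteristic points at which $(w,w_s)$ converges to some $\pm(\kappa_b,0)$ in the weighted energy norm of [MZ4]. That norm is weaker than $\|\cdot\|_1$. For $p<p_c$, Theorem 1 of [MZ4] states that $\mathcal R_0$ is open and that $T$ is $C^1$ on it, with $\nabla T=b$. In particular, all points of $\mathcal R_0$ are supported. By our Theorem 1, all supported points lie in $\mathcal R_0$.

(4) The solution is smooth on its maximal domain. Fix $A>1$ and set
$$m_k(\lambda)=\|\partial\nabla^ku_\lambda(1)\|_{L^2(|x|<A)}.$$
By Theorem 1 it suffices to show that each $m_k$ is bounded as $\lambda\to0$. For $\frac12\le t\le1$, the energy inequality gives
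$$\|\partial\nabla^ku_\lambda(t)\|_{L^2(|x|<At)}\le m_k(\lambda)+\int_t^1\|\nabla^k(u_\lambda^3)(\tau)\|_{L^2(|x|<A\tau)}\,d\tau.$$
At $t=\frac12$ the left side equals $2^{k+1/2}m_k(\lambda/2)$.

For $k=1$, Theorem 1 and the embedding $H^1\subset L^6$ give, uniformly in $\tau$,
$$\|\nabla(u_\lambda^3)\|_2\le3\|u_\lambda^2-2\tau^{-2}\|_3\|\nabla u_\lambda\|_6+C\le o(1)\|\nabla^2u_\lambda\|_2+C.$$
Absorbing the small term, we get $m_1(\lambda/2)\le\frac12m_1(\lambda)+C$ for small $\lambda$. So $m_1$ is bounded.

For $k\ge2$, $H^k$ is an algebra, so the integral is bounded by induction on $k$. The same recursion then bounds $m_k$. ∎

## 7. Proof of Theorem 4

After reversing time, $u=t^{-a}w(x/t)$. Since $u_\lambda=u$, condition (3.4) holds trivially. For $p\le p_c$, the right side of (5.1) is zero, so $w$ is constant.

Let $p_c<p<p_S$. Take $d=N$, $\varepsilon=n-N\in(0,1)$, and $f$ as in (4.5). No correction $\Gamma$ is needed, because self-similarity gives $\alpha=0$ in (4.9).

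We smooth $f$ at $r=1$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $k$ put
$$f^k=f(1)+\vartheta(k|r-1|)\,\big(f-f(1)\big),\qquad\chi^k=t^\varepsilon f^k(R/t),\qquad X^k=\chi^k\partial_t.$$
Apply (5.2) to $X^k$ with $\zeta=\zeta_1(t/\lambda)-\zeta_1(t/\Lambda)$. The last integral vanishes, because $u$ is self-similar and $X^k$ is homogeneous. Using (4.4) and homogeneity, we obtain
$$\int_{\mathbb R^N}Q_{X^k}(\partial v)(1,y)\,dy=\frac an\int_{\mathbb R^N}(\mathcal M_N\chi^k)(1,y)\;w\;y\cdot\nabla w\,dy. \tag{7.1}$$

Fix $\theta\in(\frac{1-\varepsilon}2,\frac12)$. By (4.8), near $r=1$,
$$|f'|\le C|r-1|^{-\theta},\qquad|f-f(1)|\le C|r-1|^{1-\theta}.$$
Hence $f^k\to f$ uniformly, and the coefficient $P_2$ for $f^k$ converges uniformly to that for $f$. Also $f^k$ is nonincreasing, so its coefficient $F$ is at least $\varepsilon f^k$. Since $f^k=f$ for $|r-1|\ge2/k$, (4.9) and (4.10) show that for large $k$ the left side of (7.1) is at least
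$$\frac\varepsilon{2n}\int f(|y|)\,|\nabla w|^2\,dy.$$

By (4.6), $(\mathcal M_N\chi^k)(1,\cdot)$ is supported in the shell $\Sigma_k=\{|r-1|\le2/k\}$. It is $O(k^\theta)$ there, since the coefficient of $(f^k)''$ is $r^2-1$. The trace theorem on spheres gives $\|w\|_{L^2(\Sigma_k)}\le Ck^{-1/2}$. So the right side of (7.1) is $O(k^{\theta-1/2})$, which tends to zero.

Therefore $\nabla w=0$. The only constant profiles are $0$ and $\pm\kappa$. ∎
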